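\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm, mathrsfs, enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cons}[thm]{Construction}
\numberwithin{equation}{thm}
\setlist[enumerate]{label=(\thethm.\arabic*), itemsep=1ex}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bT}{\mathbb T}
\newcommand{\sO}{\mathscr O}
\newcommand{\sL}{\mathscr L}
\newcommand{\sH}{\mathscr H}
\newcommand{\sI}{\mathscr I}
\newcommand{\sP}{\mathscr P}
\newcommand{\sA}{\mathscr A}
\newcommand{\cF}{\mathcal F}
\newcommand{\HH}{\mathrm H}
\newcommand{\op}{^{\mathrm{op}}}
\DeclareMathOperator{\End}{End}
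\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\title{On the Kodaira problem for finite \'etale quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that algebraic approximability of compact K\"ahler manifolds does not descend along finite \'etale covers.
Descent already fails for double covers in dimension four, which is the lowest possible dimension.
For an arbitrary finite group acting freely, we determine which sets of subgroups can occur as the set of those with approximable quotient: any set closed under conjugation and passage to subgroups does.
The remaining quotients can be arranged to have no K\"ahler bimeromorphic model of projective homotopy type.
The obstruction is a $2$-adic invariant of a quaternion algebra.
\end{abstract}

\maketitle

\section{Introduction}

The Kodaira problem asks which compact K\"ahler manifolds are limits of projective ones in a holomorphic family.
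We call these manifolds \emph{approximable}, see Definition~\ref{def approx}.
All compact K\"ahler manifolds of dimension at most three are approximable, by work of Kodaira~\cite{Kod63a} and Lin~\cite{Lin17}.
Voisin found manifolds of every dimension $\ge 4$ that are not~\cite{Voi04}, and later she found examples that cannot be repaired by passing to another smooth bimeromorphic model~\cite{Voi06}.

The structure theorems of K\"ahler geometry often describe a manifold only up to a finite \'etale cover.
Projectivity is insensitive to such covers, and so is the K\"ahler property.
Approximations clearly lift to them.
This leaves the converse.

\begin{ques}[Descent of approximations] \label{descent}
Let $Y \to X$ be a finite \'etale cover of compact K\"ahler manifolds.
If $Y$ is approximable, must $X$ be approximable?
\end{ques}

For a Galois cover, this asks whether approximations can be chosen equivariantly.
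We do not know a reference stating the question in this generality, but descent of this kind is a recurring step in the subject.
Campana, Claudon and Eyssidieux proved that a linear K\"ahler group has a projective subgroup of finite index~\cite{CCE14}.
Claudon removed the passage to a subgroup by approximating smooth families of tori equivariantly~\cite{Cla18}, and Jiang and Li have now shown that all K\"ahler groups are projective~\cite{JL26}.
Question~\ref{descent} has a positive answer for manifolds with vanishing first Chern class~\cite{BGL22} and, more generally, with nef canonical bundle, since these are always approximable by a theorem of Hacon and Wang~\cite{HW26}.

Our main result is a negative answer, in the strongest form compatible with the lifting of approximations.
A set of subgroups of a group $G$ is called a \emph{family} if it is closed under conjugation and under passing to subgroups.
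If a finite group $G$ acts freely on a compact K\"ahler manifold $Y$, the subgroups $\Gamma$ for which $Y/\Gamma$ is approximable form a family.
There is no other restriction.

\begin{thm}[Prescribing the approximable quotients] \label{main}
Let $G$ be a finite group and $\cF$ a family of subgroups of $G$.
There is a compact K\"ahler manifold $Y$ with a free holomorphic $G$-action such that for every subgroup $\Gamma \subset G$ the following holds:
\begin{enumerate}
\item \label{main.yes} If $\Gamma \in \cF$, then $Y/\Gamma$ is approximable.
\item \label{main.no} If $\Gamma \notin \cF$, then no compact K\"ahler manifold bimeromorphic to $Y/\Gamma$ is homotopy equivalent to a projective manifold.
In particular, none of them is approximable.
\end{enumerate}
\end{thm}

For instance, let $\cF$ consist of all proper subgroups of a group $G \ne 1$.
We obtain a $G$-cover $Y \to X$ in which every intermediate cover is approximable except $X$ itself.
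So no hypothesis on the Galois group restores descent, and descent cannot be tested on cyclic or Sylow subgroups.

The manifolds in Theorem~\ref{main} have large dimension.
A separate construction determines the dimensions in which Question~\ref{descent} has a negative answer.

\begin{thm}[Failure of descent from dimension four on] \label{four}
For every $n \ge 4$, there is a compact K\"ahler manifold of dimension $n$ which is not approximable, but has an approximable \'etale double cover.
\end{thm}

Both constructions use Voisin's two ways of recording endomorphisms of a torus in a manifold: blowing up their graphs~\cite{Voi04}, and forming $\bP^1$-bundles from twisted Poincar\'e bundles~\cite{Voi06}.
Fibre products of projective bundles over tori had been proposed as test cases by Demailly, Eckl and Peternell~\cite{DEP05}.
The idea of locating Hodge substructures by means of the circle action on the cohomology algebra is due to Deligne, see~\cite{Voi04}.

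The main new ingredient is Proposition~\ref{torus}.
It provides a torus $T$ with an action of a quaternion algebra such that $T$ cannot be deformed to an abelian variety together with this action, whereas \emph{every} power $T^r$ with $r \ge 2$ can.
For Voisin's tori the obstruction comes from the Galois group of a number field.
Here it also depends on the ramification of the algebra at a place above~$2$.

\subsection*{Open questions}

Our manifolds have infinite fundamental group, and we do not know whether $Y$ in Theorem~\ref{main} can always be chosen simply connected.
We also do not know the smallest dimension in which the conclusion of Theorem~\ref{main} can hold for $G = \Z/2\Z$ and $\cF = \{ 1 \}$.

\section{Definitions and basic facts}

\subsection*{Approximations}

Manifolds are connected.
A \emph{deformation} of a compact complex manifold $X$ is a proper flat morphism to a germ $(S, 0)$ with central fibre $X$.

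\begin{dfn}[Algebraic approximation] \label{def approx}
A deformation of $X$ is an \emph{algebraic approximation} if its fibres are projective over a sequence of points converging to~$0$.
If one exists, $X$ is \emph{approximable}.
\end{dfn}

After pulling back to a resolution of $S_{\mathrm{red}}$ and passing to a subsequence, we may assume that $S$ is a ball.
The family is then differentiably trivial.
Hence an approximable manifold is diffeomorphic to a projective one.
Moreover, any finite \'etale cover of $X$ extends to the family together with its deck transformations, so it is approximable too.

\subsection*{Hodge structures}

A complex torus is a quotient $H_\R/\Lambda$, where $\Lambda$ is a lattice in a $\Q$-vector space $H$ and $H_\R = H \otimes_\Q \R$ carries a complex structure $J$.
We call $J$ \emph{polarizable} if the torus is projective.
This does not depend on $\Lambda$, and it passes to duals and to $J$-stable rational subspaces and quotients.
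We identify $\HH^2$ of the torus with the space of alternating forms on $H$.

If $X$ is a compact K\"ahler manifold, the circle group acts on the graded algebra $\HH^*(X, \R)$, with $z$ acting by $z^{p-q}$ on $\HH^{p,q}$.
This action commutes with holomorphic automorphisms.
It determines a complex structure on $\HH_1(X, \R)$, which is polarizable if $X$ is projective.

\subsection*{Complex tori}

All our approximations come from the following two lemmas.

\begin{lem}[Approximation by conjugation] \label{conjugation}
Let $T = (H_\R/\Lambda, J)$ be a complex torus and $R \subset \End_\Q(H)$ a subalgebra.
Assume that $J$ is conjugate under $R_\R^\times$ to a polarizable complex structure.
Then $T$ has an algebraic approximation by tori, over a ball, with the following properties:
\begin{enumerate}
\item Every subtorus given by an $R$-stable subspace of $H$ extends to a family of subtori, and every torsion point extends to a section.
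\item Every endomorphism of $H$ commuting with $J$ and $R$ is complex linear on all fibres.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Phi \subset H_\C$ be the $(-i)$-eigenspace of $J$.
For $g$ in a small ball around $1 \in R_\C^\times$, the quotients $H_\C/(g\Phi + \Lambda)$ form a holomorphic family of tori, which has both properties.
For real $g$, the complex structure of the fibre is $gJg^{-1}$.

Write $J = g_0 J_0 g_0^{-1}$ with $J_0$ polarizable and $g_0 \in R_\R^\times$, and choose $g_n \in R^\times$ converging to $g_0$.
The parameters $g_n g_0^{-1}$ tend to $1$.
The corresponding complex structures $g_n J_0 g_n^{-1}$ are polarizable because $g_n$ is rational.
\end{proof}

\begin{lem}[Extending line bundles] \label{extension}
Let $\pi \colon \sA \to S$ be a family of tori over a ball, and $\sL$ a line bundle on the central fibre $A$.
If $\mathrm c_1(\sL)$ has type $(1,1)$ on all fibres, then $\sL$ extends to $\sA$.
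\end{lem}

\begin{proof}
We use the exponential sequence, as is done for Poincar\'e bundles in~\cite[Prop.~5.2]{GS20}.
The sheaves $R^j\pi_*\sO_\sA$ are locally free and commute with base change, and $\HH^j(\sA, \sO_\sA) = \HH^0(S, R^j\pi_*\sO_\sA)$.
So $\mathrm c_1(\sL) \in \HH^2(\sA, \Z)$ maps to zero in $\HH^2(\sA, \sO_\sA)$ and is the class of a line bundle on $\sA$.
Since $\HH^1(\sA, \sO_\sA) \to \HH^1(A, \sO_A)$ is surjective, this bundle can be adjusted to restrict to $\sL$.
\end{proof}

\begin{lem}[Tori with few subvarieties] \label{ueno}
Let $A$ be a product of simple non-projective tori of dimension $\ge 3$.
Then every proper closed analytic subset of $A$ has codimension $\ge 3$.
\end{lem}

\begin{proof}
Let $Z \subset A$ be an irreducible subvariety and $A'$ the identity component of its stabilizer.
By~\cite[Thm.~10.9]{Uen75}, $Z/A'$ lies in a translate of an abelian subvariety of $A/A'$.
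Every subquotient of $A$ is isogenous to a product of some of the given factors.
So this abelian subvariety is trivial, $Z$ is a translate of $A'$, and $\dim A/A'$ is zero or at least three.
\end{proof}

\section{The example: construction and properties}

We construct in turn a quaternion algebra, a torus on which it acts, and the manifold $Y$ of Theorem~\ref{main}.
The first two depend on an even integer $d \ge 10$, which will be fixed in Construction~\ref{construction}.

\subsection{A quaternion algebra}

Let $E = \Q_2(\sqrt{-1}, \sqrt 2, \sqrt 5)$ be the compositum of all quadratic extensions of $\Q_2$.
It has degree $8$, and every rational number is a square in~$E$.

\begin{lem}[Two number fields] \label{fields}
There are number fields $K$ and $M$ with the following properties:
\begin{enumerate}
\item \label{fields.K} $K$ is totally imaginary of degree $d$, its only subfields are $\Q$ and $K$, and $K \otimes \Q_2 \cong E \times \Q_2^{d-8}$.
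\item \label{fields.disjoint} $K \otimes_\Q L$ is a field for every totally real or CM field $L$.
\item \label{fields.M} $M$ is a CM field of degree $6$, and $M \otimes_\Q E$ is a field.
\end{enumerate}
\end{lem}

\begin{proof}
By weak approximation and Krasner's lemma, there is a monic polynomial $f \in \Q[t]$ of degree $d$, integral at $3$ and $5$, with the following local behaviour.
It has no real root, it defines the algebra $E \times \Q_2^{d-8}$ over $\Q_2$, it is irreducible modulo~$3$, and it has an irreducible factor of degree $d-1$ modulo~$5$.
Its Galois group is transitive and contains a $(d-1)$-cycle, hence is doubly transitive.
So $K = \Q[t]/(f)$ satisfies~\ref{fields.K}.

The field $K$ is neither totally real nor CM, as it has no subfield of index two.
If $L$ is totally real or CM, then so is every subfield of its Galois closure $\widetilde L$.
Thus $K \cap \widetilde L = \Q$, which gives~\ref{fields.disjoint}.

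Let $M^+ = \Q(\cos \frac{2\pi}7)$.
The prime $2$ is inert in this totally real cubic field, so $M_2^+ = M^+ \otimes \Q_2$ is a cubic extension of $\Q_2$.
It has $32$ square classes, while $\Q_2$ has only~$8$.
By weak approximation there is a totally negative $w \in M^+$ whose square class in $M_2^+$ does not come from $\Q_2$.
Put $M = M^+(\sqrt w)$.
The algebra $M^+ \otimes_\Q E$ is a field, since $3$ and $8$ are coprime.
It is obtained from $M_2^+$ by adjoining the square roots of all elements of $\Q_2$.
By Kummer theory $w$ is not a square in it, proving~\ref{fields.M}.
\end{proof}

We use three standard facts on central simple algebras over a number field~\cite[Ch.~13, 17, 18]{Pie82}.
Any even number of finite places is the ramification set of a quaternion algebra.
A finite field extension splits this algebra if all its local degrees over the ramified places are even.
A splitting field of degree $2r$ embeds into the algebra of $r \times r$ matrices over it.

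Choose places $v$ and $v'$ of $K$ with $K_v = E$ and $K_{v'} = \Q_2$, and let $D$ be the quaternion division algebra over $K$ ramified exactly at $v$ and $v'$.
It has a $K$-basis
\[ U = \{ 1, a, b, ab \}, \qquad a^2 = \alpha \in K, \quad b^2 = \beta \in K, \quad ba = -ab. \]
Multiplying $a$ and $b$ by general elements of $K$, we arrange that
\[ \alpha, \ \beta, \ \alpha\beta, \ \alpha/\beta \ \notin \ \Q. \tag{$*$} \]
In particular $K = \Q(\alpha)$, so $a$ and $b$ generate $D$ as a $\Q$-algebra.
After a further rescaling by integers, they lie in an order $\Lambda \subset D$.

\subsection{A torus and its powers}

Let $V$ be $D$, regarded as a left $D$-module.
The $D$-linear complex structures on $V_\R^r$ are the square roots of $-1$ in
\[ \End_D(V^r) \otimes_\Q \R = \mathrm M_r(D\op) \otimes_\Q \R \cong \mathrm M_{2r}(\C)^{d/2}. \]
We call such a structure \emph{balanced} if each of its $d/2$ components has trace zero.
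Any two balanced structures are conjugate in this algebra, and direct sums of balanced structures are balanced.

\begin{prp}[Polarizable structures exist exactly in rank $\ge 2$] \label{torus}
With $D$ and $V$ as above, the following holds:
\begin{enumerate}
\item \label{torus.one} No $D$-linear complex structure on $V_\R$ is polarizable.
\item \label{torus.more} For every $r \ge 2$, there is a polarizable balanced complex structure on $V_\R^r$.
\item \label{torus.simple} For some balanced complex structure on $V_\R$, the torus $V_\R/\Lambda$ is simple.
\end{enumerate}
\end{prp}

\begin{proof}
For a $D$-linear complex structure $J$ on $V_\R$, let $R(J) \subset D\op$ be the smallest $\Q$-subalgebra whose real span contains $J$.
It is a division algebra different from $\Q$.
A rational subspace of $V$ is $J$-stable if and only if it is $R(J)$-stable.
Likewise, a rational endomorphism commutes with $J$ if and only if it commutes with $R(J)$.

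For~\ref{torus.one}, suppose that $J$ is polarizable and put $R = R(J)$.
The commutant of $R$ in $\End_\Q(V)$ is the endomorphism algebra of an abelian variety.
By the double centralizer theorem, it is simple and has the same centre $L$ as $R$.
Positivity of the Rosati involution shows that $L$ is totally real or CM~\cite[\S5.5]{BL04}.
By~\ref{fields.disjoint}, the algebra $R \otimes_\Q K$ is simple, so the natural map $R \otimes_\Q K \to D\op$ is injective.
Therefore $R$ is a quadratic field or a quaternion algebra over $\Q$.
In both cases it contains a quadratic field $\Q(\sqrt c)$.
Completing at $v$, we get an embedding
\[ E \times E \cong \Q(\sqrt c) \otimes_\Q K_v \hookrightarrow D\op \otimes_K K_v. \]
This is impossible, since the right-hand side is a division algebra.

For~\ref{torus.more}, it suffices to treat $r = 2$ and $r = 3$ and take direct sums.
For $r = 2$, the matrix $\left( \begin{smallmatrix} 0 & -1 \\ 1 & 0 \end{smallmatrix} \right)$ is balanced, and the resulting torus is isogenous to a power of $\C/\Z[i]$.
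For $r = 3$, consider the field $K \otimes M$.
By~\ref{fields.M}, its local degree over both $v$ and $v'$ is $6$.
So it splits $D\op$ and embeds over $K$ into $\mathrm M_3(D\op)$.
Let $J_0$ be a square root of $-1$ in $M \otimes \R \cong \C^3$.
Then $(V^3, J_0)$ is a direct sum of copies of $(M, J_0)$, which is polarizable because $M$ is a CM field.
In each factor $\mathrm M_6(\C)$, the subalgebra $M \otimes \C \cong \C^6$ is conjugate to the diagonal matrices, and $J_0$ has opposite entries at conjugate embeddings of $M$.
Hence $J_0$ is balanced.

For~\ref{torus.simple}, note that the balanced structures on $V_\R$ form a connected real analytic manifold.
Their real span is $\mathfrak{sl}_2(\C)^{d/2}$, which generates the algebra $D\op_\R$.
So each of the countably many proper $\Q$-subalgebras of $D\op$ contains only a nowhere dense set of them in its real span.
By Baire's theorem, $R(J) = D\op$ for some balanced $J$.
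The only $J$-stable rational subspaces are then $0$ and $V$.
\end{proof}

Fix $J$ as in~\ref{torus.simple} and put $T = V_\R/\Lambda$.
The dual torus $T^\vee$ is $V_\R^\vee/\Lambda^\vee$ with the complex structure $-J^t$.
Both tori are simple and non-projective, of dimension~$2d$.
For $u \in D$, define an alternating form on $V \oplus V^\vee$ by
\[ \ell_u \big( (x, \xi), (y, \eta) \big) = \eta(ux) - \xi(uy). \]
It has type $(1,1)$ because $u$ commutes with $J$.
For $u \in U$ it is integral, and we choose a line bundle $\sP_u$ on $T \times T^\vee$ with $\mathrm c_1(\sP_u) = \ell_u$.

\subsection{The manifold $Y$}

Let $G$ and $\cF$ be as in Theorem~\ref{main}.

\begin{cons}[The example] \label{construction}
Let $\Sigma$ be a disjoint union of copies of $G$, one for each subgroup $H \notin \cF$.
Divide the copy belonging to $H$ into the cosets $gH$, and call these the \emph{blocks} of $\Sigma$.
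The group $G$ acts freely on $\Sigma$ by left multiplication and permutes the blocks.
Let $k$ be four times the number of blocks.
Choose the even integer $d \ge 10$ so that
\[ 4d > 8k^2 + 2k, \]
and let $T$ be the corresponding torus.

To obtain a free action we add an auxiliary factor, in the manner of Auslander and Kuranishi~\cite{AK57}.
For each subgroup $C \subset G$ of prime order, fix an embedding of groups $\tau_C \colon C \to T$.
Set
\[ B = \prod_C \big\{ f \colon G \to T \;\big|\; f(hg) = f(g) + \tau_C(h) \text{ for all } h \in C, \ g \in G \big\}, \]
with $G$ acting by $(gf)(x) = f(xg)$.
Choosing coset representatives identifies $B$ with a power of $T$.
An element $h \in C \setminus \{ 1 \}$ changes the value $f(1)$ in the factor belonging to $C$.
So no element of prime order has a fixed point, and $G$ acts freely on $B$.

Now let
\[ A = (T \times T^\vee)^\Sigma \times B. \]
For each block $c$ and each $u \in U$, put
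\[ \sL_{c,u} = \bigotimes_{\sigma \in c} \mathrm{pr}_\sigma^* \sP_u, \qquad \ell_{c,u} = \mathrm c_1(\sL_{c,u}). \]
We define $Y$ as the fibre product over $A$ of the $k$ bundles $\bP(\sO_A \oplus \sL_{c,u})$.
It is a compact K\"ahler manifold.
The group $G$ acts freely on $A$ and permutes the line bundles $\sL_{c,u}$ in a canonical way, so it acts freely on $Y$.
\end{cons}

Let $N \subset \HH^2(A, \R)$ be the span of the classes $\ell_{c,u}$.

\begin{lem}[Properties of $N$] \label{N}
In the situation of Construction~\ref{construction}, we have:
\begin{enumerate}
\item \label{N.rank} Every non-trivial complex linear combination of the $\ell_{c,u}$ has rank greater than $8k^2 + 2k$.
In particular, $\dim N = k$.
\item \label{N.fixed} If a continuous linear circle action on $\HH_1(A, \R)$ preserves $N$, then it fixes $N$ pointwise.
\end{enumerate}
\end{lem}

\begin{proof}
Write $D \otimes_\Q \C = \prod_s \mathrm M_2(\C)$, where $s$ runs through the $d$ embeddings of $K$.
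Since $U$ is a $K$-basis, a non-trivial complex linear combination $u$ of its elements is non-zero in every factor.
Left multiplication by $u$ on $V_\C$ then has rank at least $2d$, so $\ell_u$ has rank at least $4d$.
Different blocks involve different factors of $A$, and~\ref{N.rank} follows.

For~\ref{N.fixed}, observe that the common radical of the forms in $N$ is $\HH_1(B, \R)$.
So the circle acts on $\HH_1(A, \R)/\HH_1(B, \R)$, necessarily with determinant one.
The Gram determinant on this quotient is therefore an invariant polynomial on $N$.
If $x_c = (x_{c,u})_{u \in U}$ denotes the coordinates belonging to the block $c$, this polynomial is
\[ \prod_c \prod_s Q_s(x_c)^{4|c|}, \qquad Q_s = \mathrm{diag} \big( 1, -s(\alpha), -s(\beta), s(\alpha\beta) \big), \]
as $Q_s$ is the determinant on the $s$-th factor $\mathrm M_2(\C)$.
The circle is connected, so it preserves each irreducible factor $Q_s(x_c)$ up to a scalar.
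In particular, it preserves the span of the four coordinates $x_c$.

Let $\delta$ be the real $4 \times 4$ matrix by which its infinitesimal generator acts on $x_c$.
Then $\delta^t Q_s + Q_s \delta = \lambda_s Q_s$ for scalars $\lambda_s$.
Multiplying by $Q_s^{-1}$ and taking traces gives $\lambda_s = \frac12 \tr \delta$.
Hence the trace-free part $(m_{ij})$ of $\delta$ satisfies
\[ (Q_s)_{ii} \, m_{ij} + (Q_s)_{jj} \, m_{ji} = 0 \qquad \text{for all } i, j, s. \]
For $i \ne j$, the ratio $(Q_s)_{ii}/(Q_s)_{jj}$ is not independent of $s$, by~$(*)$.
So all $m_{ij}$ vanish and $\delta$ is a real scalar.
The generator of a circle action has imaginary eigenvalues, whence $\delta = 0$.
\end{proof}

\section{$Y/\Gamma$ is approximable if $\Gamma \in \cF$}

We keep the notation of Construction~\ref{construction} and establish~\ref{main.yes}.

\begin{thm} \label{yes}
For every $\Gamma \in \cF$, the manifold $Y/\Gamma$ is approximable.
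\end{thm}

The point is that each block can be cut, compatibly with $\Gamma$, into pieces with at least two elements.
Proposition~\ref{torus} applies to each piece.

\begin{proof}
Choose representatives $c_1, \dots, c_e$ for the $\Gamma$-orbits of blocks.
If $c_j = gH$, its stabilizer in $\Gamma$ is $\Gamma_j = \Gamma \cap gHg^{-1}$.
As $H \notin \cF$ and $\cF$ is a family, $gHg^{-1}$ is not contained in $\Gamma$.
So $\Gamma_j$ has $r_j = |H|/|\Gamma_j| \ge 2$ orbits on $c_j$.
Let $p_j \subset c_j$ be a set of representatives for them.
The sets $\gamma p_j$, for $\gamma \in \Gamma$ and $1 \le j \le e$, form a partition of $\Sigma$ which refines the partition into blocks.
This gives a $\Gamma$-equivariant identification
\[ A = \prod_{j=1}^e \prod_{\gamma \in \Gamma} A_j \times B, \qquad A_j = (T \times T^\vee)^{p_j}, \]
where $\Gamma$ permutes the copies of $A_j$.
Put $\sP_{j,u} = \bigotimes_{\sigma \in p_j} \mathrm{pr}_\sigma^* \sP_u$, a line bundle on~$A_j$.
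Then $\sL_{c,u}$ is the tensor product of the pullbacks of $\sP_{j,u}$ from the factors $(j, \gamma)$ with $\gamma p_j \subset c$.

The complex structure of $T^{r_j}$ is balanced.
By~\ref{torus.more}, it is conjugate in $\mathrm M_{r_j}(D\op)_\R$ to a polarizable one.
Lemma~\ref{conjugation} gives an algebraic approximation of $T^{r_j}$ on whose fibres $D$ acts complex linearly.
Its fibre product with the dual family is an algebraic approximation $\sA_j$ of $A_j$.
The classes $\mathrm c_1(\sP_{j,u})$ stay of type $(1,1)$, since $u$ stays complex linear.
By Lemma~\ref{extension}, the bundles $\sP_{j,u}$ extend to $\sA_j$.

Lemma~\ref{conjugation}, applied with $R = \End_\Q(V)$, also gives an algebraic approximation of the bare torus $T$.
The torsion points $\tau_C(h)$ extend to it.
Carrying out the definition of $B$ fibrewise, we get a $G$-equivariant algebraic approximation of $B$.

Pull all these families back to the product of their bases.
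Form the fibre product of $|\Gamma|$ copies of each $\sA_j$ and of the deformation of $B$, and extend the $\sL_{c,u}$ by the tensor product formula above.
The associated $(\bP^1)^k$-bundle is a deformation of $Y$, and $\Gamma$ acts on it freely and fibrewise.
Over a sequence of points tending to the origin, all the tori involved are projective.
At these points the $(\bP^1)^k$-bundle and its quotient by $\Gamma$ are projective too.
\end{proof}

\section{$Y/\Gamma$ has no model of projective homotopy type if $\Gamma \notin \cF$}

This section is devoted to~\ref{main.no}.

\begin{thm} \label{no}
Let $\Gamma \notin \cF$, and let $X'$ be a compact K\"ahler manifold bimeromorphic to $Y/\Gamma$.
Then $X'$ is not homotopy equivalent to a projective manifold.
\end{thm}

We will show that the cohomology algebra of any K\"ahler model of $Y$ retains enough information about the subspace $N$ to force the classes $\ell_{c,u}$ to be Hodge classes.

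\subsection{Bimeromorphic models of toric bundles}

Number the line bundles $\sL_{c,u}$ as $\sL_1, \dots, \sL_k$.
For $m \in \Z^k$ write $\sL^m = \bigotimes \sL_i^{m_i}$, and extend $m \mapsto \mathrm c_1(\sL^m)$ to a linear isomorphism $\ell \colon \R^k \to N$.
The $\sL_i$ define a principal bundle over $A$ with group $\bT = (\C^*)^k$.
For a variety $F$ with $\bT$-action, $F_A \to A$ denotes the associated bundle, and similarly for linearized line bundles.
Thus $Y = \big( (\bP^1)^k \big)_A$.
See~\cite{Ful93} for the facts on toric varieties used below.

By Lemma~\ref{ueno}, proper analytic subsets of $A$ have codimension at least three.
In particular $A$ contains no divisor, so for $m \ne 0$ the non-trivial line bundle $\sL^m$ has no non-zero meromorphic section.

\begin{lem}[Horizontal subvarieties are toric] \label{horizontal}
Let $F$ be a smooth projective toric variety with torus $\bT$, and $Z \subset F_A$ an irreducible subvariety which surjects onto $A$.
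Then $Z = F'_A$ for an orbit closure $F' \subset F$.
\end{lem}

\begin{proof}
Let $O \subset F$ be the orbit such that $O_A$ contains the general point of $Z$, and let $F'$ be its closure.
Suppose that $Z \ne F'_A$.
Let $\pi \colon F'_A \to A$ be the projection.
For a sufficiently ample linearized line bundle $\sH$ on $F'$, the sheaf
\[ \sI = \pi_*(\sI_Z \otimes \sH_A) \subset \pi_* \sH_A = \bigoplus_{m \in I} \sL^m \]
is non-zero.
Here $I \subset \Z^k$ is the set of weights of $\HH^0(F', \sH)$, each of which occurs once.
Choose $I_0 \subset I$ such that the projection $\sI \to \bigoplus_{m \in I_0} \sL^m$ is generically an isomorphism.
Generically, $\sI$ is then the graph of a matrix whose entries are meromorphic sections of $\sL^{m'-m}$, with $m \in I_0$ and $m' \notin I_0$.
All these entries vanish.
So over a dense open subset of $A$, the sheaf $\sI$ contains a summand $\sL^m$.
This means that a non-zero eigensection of $\sH$ vanishes on the general fibre of $Z \to A$.
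But an eigensection has no zero on $O$, a contradiction.
\end{proof}

Let $f \colon Y' \to A$ be a holomorphic map from a compact complex manifold of dimension $\dim A + k$.
For $\xi \in \HH^2(Y', \R)$, we use the Gysin map to define
\[ \mu_j(\xi) = \frac{f_*(\xi^{k+j})}{(k+j)!} \in \HH^{2j}(A, \R), \qquad
q(\xi) = 2\mu_0(\xi)\mu_2(\xi) - \mu_1(\xi)^2 \in \HH^4(A, \R). \]
Replacing $\xi$ by $\xi + f^*\eta$ multiplies $\sum_j \mu_j(\xi)$ by $\exp(\eta)$, and therefore does not change~$q(\xi)$.
We write $N^2 \subset \HH^4(A, \R)$ for the span of the products of two elements of~$N$.

\begin{prp}[A quadratic invariant] \label{covariance}
Let $Y'$ be a compact K\"ahler manifold bimeromorphic to $Y$, and $f \colon Y' \to A$ the induced map, which is holomorphic as $A$ is a torus.
Then:
\begin{enumerate}
\item \label{cov.all} $q(\xi) \in N^2$ for every $\xi \in \HH^2(Y', \R)$.
\item \label{cov.kahler} If $\xi$ is a K\"ahler class, then $q(\xi) = \lambda_1^2 + \dots + \lambda_k^2$ for a basis $\lambda_1, \dots, \lambda_k$ of~$N$.
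\end{enumerate}
\end{prp}

\begin{proof}
\emph{Step 1: Toric bundles.}
Let $F$ be a smooth projective toric variety with torus~$\bT$.
We compute $q$ for $F_A \to A$.
By the Leray--Hirsch theorem, $q(\xi)$ depends only on $\xi|_F \in \HH^2(F, \R)$, and it is a polynomial function of this class.

Let $\sH$ be an ample linearized line bundle on $F$ with weight polytope $P \subset \R^k$, and let $\xi = \mathrm c_1(\sH_A)$.
For $n \ge 1$, the direct image of $\sH_A^n$ is $\bigoplus_{m \in nP \cap \Z^k} \sL^m$, and the higher direct images vanish.
Comparing the coefficients of $n^{k+j}$ in the degree $2j$ part of the Grothendieck--Riemann--Roch formula gives
\[ \mu_j(\xi) = \frac1{j!} \int_P \ell(m)^j \, dm. \]
If $m_0$ is the barycentre of $P$, it follows that
\[ q(\xi) = \vol(P) \int_P \ell(m - m_0)^2 \, dm. \]
This lies in $N^2$.
Ample integral classes are Zariski dense in $\HH^2(F, \R)$, so $q(\xi) \in N^2$ for every $\xi$.

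The vertices of $P$ depend linearly on the linearized bundle.
By homogeneity and continuity, the last formula therefore holds whenever $\xi|_F$ is a nef real class with $\int_F \xi^k > 0$, where $P$ is now a real polytope of positive volume.
For such a polytope, the symmetric tensor $\int_P (m - m_0)^{\otimes 2} \, dm$ is positive definite.
So $q(\xi)$ is the sum of the squares of a basis of $N$.

\emph{Step 2: Resolving the bimeromorphic map.}
By Hironaka's Chow lemma~\cite{Hir75} and principalization of ideals, there are blow-ups $Y_n \to \dots \to Y_0 = Y$ along smooth connected centres such that the induced map $\nu \colon Y_n \to Y'$ is holomorphic.
We claim that each $Y_i$ admits a bimeromorphic map over $A$ to some $F_A$, with $F$ as in Step~1, which is an isomorphism over the complement $A^\circ$ of a proper analytic subset of $A$.

This holds for $Y_0$.
Assume it for $Y_i$, and consider the next centre.
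If it does not surject onto $A$, remove its image from $A^\circ$.
If it does, its strict transform in $F_A$ is of the form $F'_A$ by Lemma~\ref{horizontal}.
We then replace $F$ by its blow-up along $F'$, which is again smooth, projective and toric.
This proves the claim.

\emph{Step 3: Comparison.}
Take $F$ and $A^\circ$ as in the claim for $Y_n$.
Since $A \setminus A^\circ$ has codimension at least three, the restriction $\HH^j(A, \R) \to \HH^j(A^\circ, \R)$ is bijective for $j \le 4$.
Let $\xi \in \HH^2(Y', \R)$.
By the Leray--Hirsch theorem, there is a class $\xi' \in \HH^2(F_A, \R)$ which agrees with $\nu^*\xi$ over $A^\circ$.
Gysin maps commute with restriction to open subsets of the target, so
\[ \mu_j(\xi) = \mu_j(\nu^*\xi) = \mu_j(\xi') \qquad \text{for } j \le 2. \]
Thus $q(\xi) = q(\xi')$, and~\ref{cov.all} follows from Step~1.
If $\xi$ is K\"ahler, the restriction of $\nu^*\xi$ to a general fibre $F$ is represented by a semipositive form which is positive on a dense open set.
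So $\xi'|_F$ is nef of positive volume, and Step~1 gives~\ref{cov.kahler}.
\end{proof}

\subsection{Relations among two-forms of large rank}

The next lemma is an elementary exterior analogue of the principle that forms of large strength behave like a regular sequence~\cite{AH20}.

\begin{lem}[Relations in degree four] \label{syzygy}
Let $W$ be a finite-dimensional real vector space, and let $\lambda_1, \dots, \lambda_k \in \bigwedge^2 W$ be such that every non-trivial linear combination has rank greater than $8k^2 + 2k$.
If $\omega_1, \dots, \omega_k \in \bigwedge^2 W$ satisfy $\sum \lambda_i \wedge \omega_i = 0$, then each $\omega_i$ is a linear combination of $\lambda_1, \dots, \lambda_k$.
\end{lem}

\begin{proof}
For $x, y \in W^\vee$ and $\lambda, \omega \in \bigwedge^2 W$, contraction gives
\[ \iota_y \iota_x (\lambda \wedge \omega) = \lambda(x,y) \, \omega + \omega(x,y) \, \lambda - \iota_x\lambda \wedge \iota_y\omega + \iota_y\lambda \wedge \iota_x\omega. \]
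As the $\lambda_i$ are linearly independent, there are $k$ pairs $(x_j, y_j)$ for which the matrix $\big( \lambda_i(x_j, y_j) \big)$ is invertible.
Let $W_1$ be the span of the contractions of the $\lambda_i$ and $\omega_i$ with the single vectors $x_j$ and $y_j$.
Then $\dim W_1 \le 4k^2$.
Contracting the given relation with the pairs $(x_j, y_j)$ and solving for the $\omega_i$, we obtain
\[ \omega_i = \sum_j c_{ij} \lambda_j + \gamma_i, \qquad c_{ij} \in \R, \quad \gamma_i \in \textstyle\bigwedge^2 W_1. \]

Let $\bar\lambda_i$ be the image of $\lambda_i$ in $\bigwedge^2(W/W_1)$.
Passing to this quotient lowers ranks by at most $2 \dim W_1$.
So every non-trivial linear combination of the $\bar\lambda_i$ has rank greater than $2k$.
Put $s_{ij} = c_{ij} + c_{ji}$.
The relation gives $\sum s_{ij} \bar\lambda_i \wedge \bar\lambda_j = 0$.
Contracting with $x, y \in (W/W_1)^\vee$ shows that $\sum_{i,j} s_{ij} \bar\lambda_i(x,y) \bar\lambda_j$ lies in the exterior square of the span of the $2k$ vectors $\iota_x\bar\lambda_i$, $\iota_y\bar\lambda_i$.
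It thus has rank at most $2k$, and all its coefficients $\sum_i s_{ij} \bar\lambda_i(x,y)$ vanish.
Since $x$ and $y$ are arbitrary, $s_{ij} = 0$.

The original relation now reads $\sum \lambda_i \wedge \gamma_i = 0$.
Choose a splitting $W \cong W/W_1 \oplus W_1$.
The component in $\bigwedge^2(W/W_1) \otimes \bigwedge^2 W_1$ is $\sum \bar\lambda_i \otimes \gamma_i = 0$.
The $\bar\lambda_i$ being linearly independent, all $\gamma_i$ vanish.
\end{proof}

\subsection{Proof of Theorem~\ref{no}}

The fundamental group is a bimeromorphic invariant of compact complex manifolds.
Hence there is an \'etale $\Gamma$-cover $Y' \to X'$ with $Y'$ equivariantly bimeromorphic to $Y$.
The manifold $Y'$ is K\"ahler.
The induced map $f \colon Y' \to A$ is $\Gamma$-equivariant and gives an isomorphism on $\HH^1(-, \Q)$.

Suppose that $X'$ is homotopy equivalent to a projective manifold.
The corresponding $\Gamma$-cover of that manifold is projective, and its rational cohomology algebra is equivariantly isomorphic to $\HH^*(Y', \Q)$.
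Transporting its Hodge structure, we get a circle action on the algebra $\HH^*(Y', \R)$ which commutes with $\Gamma$ and defines a polarizable complex structure on $\HH_1(A, \R)$.
From now on, all Hodge-theoretic terms refer to this new structure.

The circle acts on $\HH^*(A, \R) = \bigwedge^* \HH^1(Y', \R)$, and $f^*$ is equivariant.
It acts trivially on the top cohomology groups of $Y'$ and $A$, as these are real lines.
By Poincar\'e duality $f_*$ is equivariant, and hence so is the map $q$.

Let $\delta$ be the derivation of $\HH^*(A, \R)$ generating the action.
Choose a K\"ahler class $\xi$ for the original complex structure of $Y'$, and write $q(\xi) = \sum \lambda_i^2$ as in~\ref{cov.kahler}.
By equivariance and~\ref{cov.all}, the orbit of $q(\xi)$ is contained in $N^2$.
Differentiating, we find real numbers $c_{ij}$ with
\[ \sum_i \lambda_i \wedge \Big( 2\delta\lambda_i - \sum_j c_{ij}\lambda_j \Big) = 0. \]
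By~\ref{N.rank} and Lemma~\ref{syzygy}, each $\delta\lambda_i$ lies in $N$.
So the circle preserves $N$, and by~\ref{N.fixed} all the $\ell_{c,u}$ are Hodge classes.

Since $\Gamma \notin \cF$, one of the copies of $G$ in $\Sigma$ belongs to $\Gamma$.
Let $c$ be the block $\Gamma$ in that copy.
The quotient of $\HH_1(A, \Q)$ by the radical of $\ell_{c,1}$ is $(V \oplus V^\vee)^c$.
It is a polarizable Hodge structure, on which $\Gamma$ acts by Hodge automorphisms, permuting the summands simply transitively.
The invariant part is thus a polarizable Hodge structure on the diagonal copy of $V \oplus V^\vee$.
The forms $\ell_{c,u}$ restrict to $|\Gamma| \cdot \ell_u$ there, so the $\ell_u$ with $u \in U$ are Hodge classes.

Put $\theta_u = (u, u^t) \in \End(V \oplus V^\vee)$.
We have $\ell_u(-, -) = \ell_1(\theta_u -, -)$, and $\ell_1$ is non-degenerate.
Hence $\theta_u$ is a Hodge endomorphism for each $u \in U$.
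From $a^t b^t = (ba)^t = -(ab)^t$ we get
\[ \theta_a \theta_b + \theta_{ab} = (2ab, 0). \]
The image of this endomorphism is $V$, which is therefore a polarizable Hodge substructure.
The elements $a$ and $b$ act on it by Hodge endomorphisms, and they generate $D$.
This contradicts~\ref{torus.one}. \qed

\section{Descent fails in dimension four}

For Theorem~\ref{four} we modify the four-dimensional example of~\cite{Voi04}.
The subtori that are blown up will only record an action of $\Q(i)$.
Together with the covering involution, they record an action of a quartic field.

\begin{cons}[A fourfold with a free involution] \label{fourfold}
Let $\varphi$ be a root of $t^2 - (1+i)t + 1$.
The discriminant $-4 + 2i$ has norm $20$, so it is not a square in $\Q(i)$.
As $\varphi + \varphi^{-1} = 1 + i$, the field $K_0 = \Q(\varphi)$ contains $i$ and has degree four.
Let $s$ and $s'$ be its two embeddings into $\C$ which fix $i$.
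The pair $(s, \overline{s'})$ identifies $K_0 \otimes \R$ with $\C^2$.
Let $J_0$ be the resulting complex structure, and put $T_0 = (K_0 \otimes \R)/\Z[i, \varphi]$.

Choose a point $\tau \in T_0$ of order two, and consider the free involution
\[ \iota(x, y) = (x + \tau, -y) \]
of $T_0 \times T_0$.
Let $Z_1$ and $Z_2$ be the graphs of $1$ and $\varphi$, and put $Z_3 = \iota(Z_1)$ and $Z_4 = \iota(Z_2)$.
These are torsion translates of the graphs of $1$, $\varphi$, $-1$, $-\varphi$.
Any two of them meet transversally in finitely many torsion points.
Blow up all these points, and then the strict transforms of the $Z_j$, which are smooth and disjoint.
The result is a compact K\"ahler fourfold $\widetilde X$, to which $\iota$ lifts as a free involution.
Put $X = \widetilde X/\langle \iota \rangle$.
\end{cons}

\begin{lem}[Non-projectivity of $T_0$] \label{T0}
The torus $T_0$ is not projective.
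\end{lem}

\begin{proof}
The space $K_0 \otimes \C$ is the sum of four eigenlines, indexed by the embeddings of $K_0$.
The fields $s(K_0) = \Q(i, \sqrt{-4+2i})$ and $\bar s(K_0) = \Q(i, \sqrt{-4-2i})$ are different, as $20$ is not a square in $\Q(i)$.
So some automorphism of $\C$ fixes $s$ and takes $\bar s$ to $\overline{s'}$.
A polarization would pair the eigenlines of $s$ and $\bar s$ non-trivially, by positivity.
Being rational, it would then also pair those of $s$ and $\overline{s'}$ non-trivially.
But $J_0$ acts by $i$ on both of these, so they are orthogonal for any form of type $(1,1)$.
\end{proof}

\begin{prp}[The cover is approximable] \label{cover}
The manifold $\widetilde X$ is approximable.
\end{prp}

\begin{proof}
On $\HH_1(T_0 \times T_0, \Q) = K_0^2$, use the coordinates $u = x + y$ and $w = x - y$.
With $\kappa = (1 - \varphi)/(1 + \varphi)$, the subspaces belonging to $Z_1, \dots, Z_4$ are
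\[ w = 0, \qquad w = \kappa u, \qquad u = 0, \qquad w = \kappa^{-1} u. \]
From $1 + \varphi^2 = (1+i)\varphi$ we get $\kappa^2 = (i - 1)/(i + 3) \in \Q(i)$.
Let $R = \End_{\Q(i)}(K_0)$ act on $K_0^2$ by
\[ g \cdot (u, w) = (gu, \ \kappa g \kappa^{-1} w). \]
Since $g$ commutes with $\kappa^2$, all four subspaces are $R$-stable.

The complex structure of $T_0 \times T_0$ is given by $J_0 \in R_\R \cong \mathrm M_2(\C)$, which has eigenvalues $i$ and $-i$.
So it is conjugate under $R_\R^\times$ to $\mathrm{diag}(i, -i) \in R$.
The latter complex structure is rational, so it defines a torus isogenous to $(\C/\Z[i])^4$.
Lemma~\ref{conjugation} yields an algebraic approximation of $T_0 \times T_0$ to which the $Z_j$ and their intersection points extend.
Performing the blow-ups in this family gives an algebraic approximation of $\widetilde X$.
\end{proof}

\begin{prp}[The quotient is not approximable] \label{quotient}
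For every $m \ge 0$, the manifold $X \times \bP^m$ is not approximable.
\end{prp}

\begin{proof}
Consider a deformation of $X \times \bP^m$ over a ball.
It lifts to a deformation $(W_t)$ of $W_0 = \widetilde X \times \bP^m$ carrying a fibrewise involution.
For small $t$, the fibre $W_t$ is K\"ahler.
It defines a complex structure $J_t$ on $\HH_1(W_0, \R) = (K_0 \otimes \R)^2$, depending continuously on $t$.
This complex structure preserves the two summands, which are the eigenspaces of the involution.

The exceptional divisors over $Z_1$ and $Z_2$ are $\bP^1$-bundles whose normal bundles have degree $-1$ on the fibres.
These normal bundles have no cohomology.
By Kodaira's stability theorem~\cite{Kod63b}, a compact submanifold whose normal bundle has vanishing $\HH^1$ extends to a smooth family of submanifolds of the $W_t$.
So $J_t$ also preserves the images of the first homology groups of the two divisors, namely the graphs of $1$ and $\varphi$.

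It follows that $J_t = (J', J')$, where $J'$ commutes with $\varphi$.
Then $J'$ is one of the four square roots of $-1$ in $K_0 \otimes \R \cong \C^2$, and by continuity it is the complex structure of $T_0$.
By Lemma~\ref{T0}, $J_t$ is not polarizable.
So for small $t$, neither $W_t$ nor its quotient by the involution is projective.
\end{proof}

\section{Proof of Theorems~\ref{main} and~\ref{four}}

Given $G$ and $\cF$, let $Y$ be the manifold of Construction~\ref{construction}.
It is compact K\"ahler and $G$ acts freely on it.
Statement~\ref{main.yes} is Theorem~\ref{yes}.
Statement~\ref{main.no} follows from Theorem~\ref{no}, because an approximable manifold is diffeomorphic to a projective one.
This proves Theorem~\ref{main}.

For Theorem~\ref{four}, take $X \times \bP^{n-4}$ with $X$ as in Construction~\ref{fourfold}.
By Proposition~\ref{quotient} it is not approximable, while its \'etale double cover $\widetilde X \times \bP^{n-4}$ is approximable by Proposition~\ref{cover}. \qed

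\end{document}
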